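\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.3in]{geometry}
\usepackage[shortlabels]{enumitem}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lma}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{clm}{Claim}
\newtheorem*{intromain}{Theorem \ref{thm:main}}
\newtheorem*{introcor}{Corollary \ref{cor:alephs}}
\newtheorem*{intropat}{Theorem \ref{thm:patterns}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{qst}[thm]{Question}

\newcommand{\HOD}{\mathrm{HOD}}
\newcommand{\OD}{\mathrm{OD}}
\newcommand{\ZF}{\mathrm{ZF}}
\newcommand{\DC}{\mathrm{DC}}
\newcommand{\AD}{\mathrm{AD}}
\newcommand{\cf}{\mathrm{cf}}
\newcommand{\ran}{\mathrm{ran}}
\newcommand{\meas}{\mathrm{meas}}
\newcommand{\Hull}{\mathrm{Hull}}
\newcommand{\Col}{\mathrm{Col}}
\newcommand{\ke}{<_{\Bbbk}}
\newcommand{\ulim}{\text{-}\lim\nolimits}
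\newcommand{\res}{{\restriction}}
\newcommand{\R}{\mathbb R}
\newcommand{\cN}{\mathcal N}
\newcommand{\cH}{\mathcal H}
\newcommand{\cG}{\mathcal G}
\newcommand{\cS}{\mathcal S}

\begin{document}
\title{Supercompact cardinals in Nairian models}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that in a minimal Nairian model, \(\Theta(V_\alpha)\) is supercompact for every infinite ordinal \(\alpha\). The main tool is the comparison of Nairian models introduced by Goldberg and Sargsyan. It follows that, relative to a Woodin limit of Woodin cardinals, \(\ZF+\DC\) is consistent with all of \(\aleph_1,\aleph_2,\aleph_3,\dots\) and \(\aleph_{\omega+1}\) being supercompact to all ordinals. Earlier work gave two consecutive supercompact cardinals. From the same hypothesis, we use the new measures to make any prescribed class of successor cardinals measurable and every other uncountable cardinal singular.
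\end{abstract}

\section{Introduction}
Without the Axiom of Choice, a successor cardinal can be measurable or even supercompact. How many consecutive cardinals can have such a property at once? For measurability, Goldberg and Sargsyan \cite{GS} recently obtained infinitely many. For supercompactness the best result we know of gives two. This paper shows that infinitely many consecutive cardinals can be supercompact, and that these can be the first uncountable cardinals.

Write \(|X|\leq^*|Y|\) if \(X\) is empty or a surjective image of \(Y\), and let \(\Theta(Y)\) be the least ordinal for which this fails. For infinite \(\alpha\), put
\[\kappa_\alpha=\Theta(V_\alpha).\]
A filter is \emph{\(Y\)-complete} if it is closed under \(Y\)-indexed intersections. A filter on a family of subsets of \(X\) is \emph{normal} if it is closed under \(X\)-indexed diagonal intersections. Following \cite{BLS2}, a cardinal \(\kappa\) is \emph{supercompact to ordinals} if for every ordinal \(\gamma\) there is a normal fine \(\kappa\)-complete ultrafilter on \(P_\kappa(\gamma)\). We call \(\kappa_\alpha\) \emph{supercompact} if for every set \(X\) there is a normal fine \(V_\alpha\)-complete ultrafilter on
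\[\{x\subseteq X:|x|\leq^*|V_\alpha|\}.\]
This implies that \(\kappa_\alpha\) is supercompact to ordinals.

Our setting is that of Blue--Larson--Sargsyan \cite{BLS1,BLS2} and of \cite[Section 3.3]{GS}. Throughout the paper we assume
\begin{equation}\label{eq:hyp}
\ZF+\AD_\R+\Theta\text{ is regular}+\mathrm{HPC}+V=L(P(\R)),
\end{equation}
where HPC is Steel's hod pair capturing. Let \(I_\xi=\bigcup_{\delta<\xi}\delta^\omega\). We fix \(\xi<\Theta\) such that \(\xi\) is strongly inaccessible in \(N^+=\HOD_{I_\xi}\) and \(N=N^+\cap V_\xi\) is a minimal Nairian model \cite[Definition 1.1]{BLS2}. This situation is consistent relative to a Woodin limit of Woodin cardinals; see \cite[Corollary 3.28]{GS}.

\begin{intromain}
In \(N\), \(\kappa_\alpha\) is supercompact for every infinite ordinal \(\alpha\).
\end{intromain}

Collapsing the reals gives the first application.

\begin{introcor}
Relative to a Woodin limit of Woodin cardinals, it is consistent with \(\ZF+\DC\) that \(\aleph_{\omega+1}\) and every \(\aleph_n\) with \(0<n<\omega\) are supercompact to ordinals.
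\end{introcor}

The measures are easy to describe. Take a typical countable elementary substructure \(\sigma\) of some \(V_\theta\), and apply the functions in \(\sigma\) to all elements of \(V_\alpha\). The difficulty is completeness. We have to show that \(\sigma\) can absorb a value computed from \(\sigma\) itself and remain typical. The comparison process of \cite{GS} embeds countable Nairian models into one common model, always with typical range. We show that these embeddings cannot move the value in question downward. For this we factor measures on ordinals at \(\kappa_\alpha\) and run a Dodd--Jensen argument.

The second application uses the measures in diagonal Prikry forcing. If \(\alpha\) has countable cofinality, the cardinal structure of \(N\) between \(\kappa_\alpha\) and \(\kappa_{\alpha+1}\) is left open in \cite{GS}. Supercompactness lets us collapse all of these intervals without disturbing the other measurable cardinals.

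\begin{intropat}
Let \(A\subseteq\xi\) belong to \(N^+\). In a forcing extension of \(N^+\) there is a transitive model of \(\ZF\) of height \(\xi\) in which \(\aleph_{\zeta+1}\) carries a normal measure for \(\zeta\in A\), \(\aleph_{\zeta+1}\) has cofinality \(\omega\) for \(\zeta\notin A\), and all uncountable limit cardinals are singular.
\end{intropat}

\paragraph{Historical notes.}
Takeuti \cite{Takeuti} showed that \(\omega_1\) can be supercompact. Under determinacy, degrees of supercompactness were established for \(\omega_2\) by Becker \cite{Becker}, for the projective ordinals by Becker--Jackson \cite{BJ}, and for the regular cardinals that are Suslin or successors of Suslin cardinals by Jackson \cite{Jackson}. The closest earlier result is that of Blue--Larson--Sargsyan \cite[Section 1]{BLS2}: in \(N\), \(\omega_1\) is supercompact, and \(\omega_2\), the regular Suslin cardinals and \(\Theta\) are supercompact to ordinals. Above \(\Theta\), Goldberg--Sargsyan proved measurability and an extension theorem for filters on ordinals. They report Trang's observation that Sargsyan's quasi-club conjecture also yields consecutive measurable cardinals. We neither use nor prove that conjecture.

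Gitik \cite{Gitik85} realized arbitrary patterns of regular and singular successor cardinals from an almost huge cardinal. Apter \cite{Apter} made the regular ones Ramsey from a 3-huge cardinal. Apter--Jackson--L\"owe \cite{AJL} determined the patterns of measurability at \(\aleph_1,\aleph_2,\aleph_3\). The case \(A=\emptyset\) of Theorem \ref{thm:patterns} is proved in \cite{GS}.

The results we import are stated as Theorems \ref{thm:facts}, \ref{thm:woodin} and \ref{thm:steel}. Like \cite{GS}, we rely on unpublished work of Woodin for Theorem \ref{thm:woodin} and of Sargsyan for the consistency of the setting. Proposition \ref{prp:comparison} is the construction from \cite[Theorem 4.2]{GS}, with the realization maps recorded.

\section{Hulls in the minimal Nairian model}
In this section we work in \(N\).

\subsection{Preliminaries}
A \emph{measure} is a countably complete ultrafilter, and \(\meas(X)\) is the set of measures on \(X\). If \(U\) is a measure and each \(Z(a)\) is a measure, then \(U\ulim_a Z(a)\) consists of the sets that are \(Z(a)\)-large for \(U\)-almost every \(a\). For measures on an ordinal, the \emph{Ketonen order} is given by \(U'\ke U\) if \(U'=U\ulim_a Z(a)\) for some measures \(Z(a)\) concentrating on \(a\). For limit \(\alpha>\omega\), let \(\lambda_\alpha=\sup_{\beta<\alpha}\kappa_\beta\). A \emph{double successor} is an ordinal \(\beta+2\) with \(\beta\) infinite.

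\begin{thm}[Blue--Larson--Sargsyan, Goldberg--Sargsyan]\label{thm:facts}
The following hold in \(N\), for every infinite \(\alpha\).
\begin{enumerate}[(1)]
\item \(\DC\) holds, and for every \(X\) there is exactly one normal fine measure \(\mu_X\) on \(P_{\omega_1}(X)\).
\item For every ordinal \(\gamma\), the Ketonen order is a strict well-order of \(\meas(\gamma)\).
\item There is exactly one uniform weakly normal measure \(W_\alpha\) on \(\kappa_\alpha\) concentrating on ordinals of countable cofinality. It is \(\kappa_\alpha\)-complete. There is no \(\kappa_\alpha\)-sequence of distinct subsets of \(V_\alpha\).
\item If \(\alpha>\omega\) is a limit, then \(\lambda_\alpha\) is singular and \(\kappa_\alpha=\lambda_\alpha^+\). If \(\alpha\) is not a limit of countable cofinality, then \(\kappa_{\alpha+1}=\kappa_\alpha^+\).
\item \(V_{\alpha+1}\) is a surjective image of \(\bigcup_{\delta<\kappa_\alpha}\delta^\omega\).
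\item Let \(\alpha\) be a double successor. If \(V_\theta\) is closed under \(V_\alpha\)-sequences and \(p\in V_\theta\), there is \(X\preceq V_\theta\) with \(V_\alpha\cup\{p\}\subseteq X\) and \(|X|\leq^*|V_{\alpha+1}|\).
\item Let \(\alpha\) be a double successor and \(U\in\meas(\gamma)\). There are a cardinal \(\nu<\kappa_\alpha\) and \(f:\gamma\to\nu\) such that every function on \(\gamma\) with fewer than \(\kappa_\alpha\) values factors through \(f\) on a set in \(U\).
\end{enumerate}
\end{thm}

For (1) and (2), see \cite[Theorems 4.2 and 4.4, Section 3.1]{GS}. For (3), see \cite[Corollary 3.15, Theorem 3.27, Corollary 3.32]{GS}. For (4), see the proof of \cite[Theorem 3.27]{GS} and \cite[Theorem 10.23]{BLS1}. Item (5) is \cite[Lemma 3.25]{GS}, and (6) is the reflection principle of \cite{BLS2} as used in \cite[Section 4.1]{GS}. Item (7) is \cite[Lemma 4.12]{GS}, whose hypothesis on HOD holds under HPC.

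We record some immediate consequences. By (1), the measures \(\mu_X\) project to one another under restrictions and surjections. By (3), \(\kappa_\alpha\) is regular, \(W_\alpha\) is normal, and every function from \(\kappa_\alpha\) to \(P(V_\alpha)\) is constant \(W_\alpha\)-almost everywhere. In particular, \(W_\alpha\) is \(V_\alpha\)-complete. If \(\alpha\) is a successor, then \(|V_\alpha^\omega|=|V_\alpha|\), so by (5), \(V_{\alpha+1}\) has a \emph{filtration}: it is an increasing union \(\bigcup_{\delta<\kappa_\alpha}\Gamma_\delta\) with \(|\Gamma_\delta|\leq^*|V_\alpha|\). By regularity, the range of any function from \(V_\alpha\) to \(V_{\alpha+1}\) is contained in some \(\Gamma_\delta\).

\begin{lma}\label{lma:collection}
Let \(\alpha>\omega\) be a successor and \(R\) a relation with domain \(V_\alpha\). There is a function \(f\) on \(V_\alpha\) such that every \(y\in V_\alpha\) is \(R\)-related to an element of \(\ran(f)\).
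\end{lma}
\begin{proof}
By (6) at \(\alpha+1\), there is such a function with domain \(V_{\alpha+2}\). Restricting it to one term of a filtration gives one with domain \(V_{\alpha+1}\). Doing this again gives \(f\).
\end{proof}

\begin{defn}
For sets \(\sigma\) and \(Y\), let
\[\sigma[Y]=\{f(y):f\in\sigma\text{ is a function and }y\in Y\cap\mathrm{dom}(f)\}.\]
An ordinal \(\theta\) is \emph{suitable for \(\alpha\)} if \(\cf(\theta)\geq\kappa_\alpha\). For such \(\theta\) and \(X\subseteq V_\theta\), let \(U_{\alpha,X}\) be the image of \(\mu_{V_\theta}\) under \(\sigma\mapsto\sigma[V_\alpha]\cap X\).
\end{defn}

If \(\theta\) is suitable, then \(V_\theta\) is closed under \(V_\alpha\)-sequences. It follows that \(U_{\alpha,X}\) does not depend on \(\theta\). It is a fine measure.

\begin{lma}\label{lma:hulls}
Let \(\theta\) be suitable for \(\alpha>\omega\), let \(Y=V_\alpha\), and let \(\sigma\preceq V_\theta\) be countable with \(\alpha\in\sigma\).
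\begin{enumerate}[(1)]
\item \(\sigma\subseteq\sigma[Y]\) and \(|\sigma[Y]|\leq^*|Y|\).
\item If \(\sigma\subseteq\tau\subseteq\sigma[Y]\), then \(\tau[Y]=\sigma[Y]\).
\item If \(\alpha\) is a successor, then \(\sigma[Y]\preceq V_\theta\).
\end{enumerate}
\end{lma}
\begin{proof}
For (1) and (2), use constant functions and a bijection between \(Y\times Y\) and \(Y\) in \(\sigma\). Item (3) follows from Lemma \ref{lma:collection} by the Tarski--Vaught test.
\end{proof}

\subsection{Factoring measures}
For the rest of this section, \(\alpha\) is a double successor, \(Y=V_\alpha\) and \(\kappa=\kappa_\alpha\).

\begin{defn}
A \emph{resolution} of \(U\in\meas(\gamma)\) is a function \(F:\gamma\to\meas(\gamma)\) with fewer than \(\kappa\) values such that for every family \((B_y)_{y\in Y}\) of subsets of \(\gamma\), for \(U\)-almost every \(a\),
\[\forall y\in Y\ \bigl(a\in B_y\iff B_y\in F(a)\bigr).\]
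\end{defn}

The next lemma is a choiceless relative of the factorization theorems in \cite{UA}, which go back to Silver's work on indecomposable ultrafilters.

\begin{lma}\label{lma:resolution}
Every measure on an ordinal has a resolution.
\end{lma}
\begin{proof}
Let \(U\in\meas(\gamma)\), take \(f:\gamma\to\nu\) as in Theorem \ref{thm:facts}(7), and let \(D=f_*(U)\). Since \(\kappa=\kappa_{\alpha-1}^+\), each \(c<\nu\) satisfies \(|c|\leq^*|V_{\alpha-1}|\). So the well-orderable set \(\meas(c)\) injects into \(P(Y)\), and has size less than \(\kappa\). By regularity,
\begin{equation}\label{eq:few}
\Bigl|\bigcup\nolimits_{c<\nu}\meas(c)\Bigr|<\kappa.
\end{equation}

Choose \(W:\nu\to\meas(\gamma)\) with \(U=D\ulim_cW(c)\) so that the Ketonen rank of \(W(c)\) is minimal modulo \(D\). The constant function \(U\) is a candidate. Order \(\gamma\times\nu\) lexicographically, and define two measures on it:
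\[B\in\Pi_0\iff\forall^Dc\ \forall^{W(c)}a\ (a,c)\in B,\qquad
B\in\Pi_1\iff\forall^Ua\ (a,f(a))\in B.\]
Both have marginals \(U\) and \(D\). We show that \(\Pi_0=\Pi_1\).

Suppose \(\Pi_0\ke\Pi_1\). Then \(\Pi_0=U\ulim_aZ(a)\), where \(Z(a)\) concentrates below \((a,f(a))\). If almost every \(Z(a)\) concentrates on \(a\times\nu\), then the first marginals witness \(U\ke U\). Otherwise almost every \(Z(a)\) concentrates on \(\{a\}\times f(a)\). By \eqref{eq:few} and the choice of \(f\), its second marginal is almost everywhere a function of \(f(a)\). This function witnesses \(D\ke D\). Both conclusions are impossible.

Suppose \(\Pi_1\ke\Pi_0\). Then \(\Pi_1=\Pi_0\ulim Z(a,c)\), where \(Z(a,c)\) concentrates below \((a,c)\). If almost every \(Z(a,c)\) concentrates on \(a\times\nu\), let \(W'(c)\) be the first marginal of \(W(c)\ulim_aZ(a,c)\). Then \(U=D\ulim_cW'(c)\) and \(W'(c)\ke W(c)\) almost everywhere, against the choice of \(W\). Otherwise almost every \(Z(a,c)\) concentrates on \(\{a\}\times c\). Since \(\Pi_1\) concentrates on the graph of \(f\), we get \(f(a)<c\) for \(\Pi_0\)-almost every \((a,c)\). Then the measures \(f_*(W(c))\) witness \(D\ke D\).

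Thus \(\Pi_0=\Pi_1\), so \(W(c)\) concentrates on \(f^{-1}\{c\}\) for almost every \(c\). Put \(F(a)=W(f(a))\). Given \((B_y)_{y\in Y}\), the function \(a\mapsto\{y:a\in B_y\}\) has fewer than \(\kappa\) values by Theorem \ref{thm:facts}(3). So it factors through \(f\) on some \(B\in U\). For almost every \(a\), the set \(B\cap f^{-1}\{f(a)\}\) contains \(a\) and belongs to \(F(a)\). Each \(B_y\) either contains this set or is disjoint from it.
\end{proof}

\subsection{Types over a hull}
Fix an infinite ordinal \(\gamma\). We identify each \(\gamma^n\) with an ordinal. A \emph{tower} on \(\gamma\) is a sequence \(t=(t_n)_{n<\omega}\) with \(t_n\in\meas(\gamma^n)\) and \(t_{n+1}\) projecting to \(t_n\). It is \emph{countably complete} if any sets \(B_n\in t_n\) have a \emph{thread}, that is, some \(a\in\gamma^\omega\) with \(a\res n\in B_n\) for all \(n\). Replacing measures by their Ketonen ranks, we regard towers as sequences of ordinals.

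\begin{lma}\label{lma:trees}
There are trees \(T_\gamma\) and \(S_\gamma\) on pairs of ordinals, definable from \(\gamma\), such that \(p[T_\gamma]\) is the set of countably complete towers on \(\gamma\) and \(p[S_\gamma]\) is the set of the other towers on \(\gamma\).
\end{lma}
\begin{proof}
Let \(S_\gamma\) be the Martin--Solovay tree. Its branches are pairs \((t,\zeta)\), where \(t\) is a tower, \(\zeta_n<j_{t_n}(\gamma^+)\), and \(\zeta_{n+1}\) is less than the image of \(\zeta_n\) in the ultrapower by \(t_{n+1}\). If some sets \(B_n\in t_n\) have no thread, the rank function of the tree of attempts to find one gives a branch. Conversely, functions representing the \(\zeta_n\) give sets with no thread.

Let \(j\) be the ultrapower of the ordinals by \(\mu_Z\), where \(Z=P(\gamma^{<\omega})\). The branches of \(T_\gamma\) are the pairs \((t,\zeta)\) with \(\zeta\in j(\gamma)^\omega\) and \(t_n=\{B\subseteq\gamma^n:\zeta\res n\in j(B)\}\). Given a branch and sets \(B_n\in t_n\), choose functions representing the \(\zeta_n\). Their values at almost any \(\sigma\) form a thread. Conversely, if \(t\) is countably complete, let \(a(\sigma)\) be the leftmost thread of the sets \(\bigcap(\sigma\cap t_n)\). The coordinates of \(a(\sigma)\) represent a branch.
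\end{proof}

\begin{prp}\label{prp:types}
Let \(\theta>\gamma\) be suitable for \(\alpha\). For \(\mu_{V_\theta}\)-almost every \(\sigma\) and every \(a\in\gamma^\omega\), there is a countably complete tower \(t\) such that for all \(n\):
\begin{enumerate}[(1)]
\item \(t_n\in\sigma[Y]\), and \(t_n=F(a\res n)\) for some \(F\in\sigma\).
\item If \(B\in\sigma[Y]\) and \(B\subseteq\gamma^n\), then \(B\in t_n\) if and only if \(a\res n\in B\).
\end{enumerate}
\end{prp}
\begin{proof}
Say that \(u\) \emph{realizes \(U\) over \(\sigma\)} if \(u\in\bigcap(\sigma\cap U)\). If \(U\) is the image of \(\mu_{V_\theta}\) under a function \(\sigma\mapsto u(\sigma)\in\gamma^n\), then by fineness and normality, for almost every \(\sigma\), \(U\in\sigma\) and \(u(\sigma)\) realizes \(U\) over \(\sigma\). Applying this to the least counterexample, we see that for almost every \(\sigma\), each \(u\in\gamma^{<\omega}\) realizes some measure \(U\in\sigma\).

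Take such a \(\sigma\preceq V_\theta\), with \(\alpha,\gamma\in\sigma\). If \(u\) realizes \(U\) and \(F\in\sigma\) is a resolution of \(U\), put \(t^\sigma(u)=F(u)\). Since \(|\ran(F)|\leq^*|Y|\), this measure lies in \(\sigma[Y]\). By the definition of a resolution, it contains a subset \(B\in\sigma[Y]\) of \(\gamma^{|u|}\) exactly when \(u\in B\). As \(\sigma[Y]\preceq V_\theta\), only one measure in \(\sigma[Y]\) has this property. Hence \(t^\sigma(u)\) is well defined, and \(t^\sigma(a)=(t^\sigma(a\res n))_{n<\omega}\) is a tower satisfying (1) and (2).

Suppose that for almost every \(\sigma\), some \(t^\sigma(a)\) is not countably complete. The pairs \((a,\zeta)\) with \((t^\sigma(a),\zeta)\in[S_\gamma]\) are the branches of a tree on ordinals. Let \(a(\sigma)\) be the first coordinate of its leftmost branch. For each \(n\), choose a resolution \(F_n\) of the image of \(\mu_{V_\theta}\) under \(\sigma\mapsto a(\sigma)\res n\).

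For almost every \(\sigma\), the sequence \((F_n)_{n<\omega}\) belongs to \(\sigma\), and the tower \(t=t^\sigma(a(\sigma))\) satisfies \(t_n=F_n(a(\sigma)\res n)\). The set \(\prod_n\ran(F_n)\) belongs to \(\sigma\) and is a surjective image of \(Y\). Thus \(t\in\sigma[Y]\). By elementarity, \(\sigma[Y]\) contains a sequence of sets \(B_n\in t_n\) with no thread. By (2), \(a(\sigma)\) is a thread, a contradiction.
\end{proof}

\section{Comparing countable models}
We return to \(V\). Let \(\cH\) be \(\HOD\) with a predicate for the \(\Sigma_2\)-theory of \(V\) in ordinal parameters. In proving a statement about \(N\), we may take \(\xi\) to be the least counterexample. So in this section and the next we assume that \(\xi\) is definable.

\begin{thm}[{Woodin; see \cite[Theorems 2.4 and 4.1, and the proof of Theorem 4.2]{GS}}]\label{thm:woodin}
There are an inner model \(M\subseteq\HOD\) of \(\mathrm{ZFC}\), a limit \(\eta>\xi\) of Woodin cardinals of \(M\), and a generic elementary embedding \(j:V\to D\), where \(D\) is a derived model of \(M\) at \(\eta\), with the following properties. Both \(M\) and \(i=j\res\cH\) are definable over \(\cH\), the structure \(j(\cH)\) is definable over \(M\), \(i\res\xi\in M\cap D\), and \(M\cap V_\xi=\HOD\cap V_\xi\).
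\end{thm}

Fix \(\Omega\) of countable cofinality such that \(V_\Omega\preceq_{\Sigma_n}V\) for a sufficiently large \(n\). Then \(j(\Omega)=\Omega\). When \(\cH\), \(M\), \(D\) and \(\cN=(N^+,\in,\cH)\) are treated as structures, we cut them off at \(\Omega\). By absoluteness and the elementarity of \(j\), a countable structure that embeds elementarily into \(j(\cH)\) also embeds into \(\cH\). If the first embedding sends an element below \(j(\zeta)\), the second can be chosen to send it below \(\zeta\). Let \(\R^*=\R\cap M\).

\begin{thm}[{Neeman, Steel; see \cite{Steel} and the proof of \cite[Theorem 2.5]{GS}}]\label{thm:steel}
Suppose \(\bar M\) is transitive and countable in \(M\), \(\rho:\bar M\to M\) is an elementary embedding in \(M\), \(\rho(\bar\eta)=\eta\), and \(\zeta<\bar\eta\). There are an iteration map \(\pi:\bar M\to M^*\) with critical point above \(\zeta\) and an elementary \(\rho^*:M^*\to M\) with \(\rho^*\circ\pi=\rho\) such that \(\R^*\) is the set of reals of a symmetric collapse of \(M^*\) at \(\pi(\bar\eta)\). The pointclass \(\mathrm{Hom}^*\) of this collapse is a Wadge initial segment of \(\mathrm{Hom}_{<\eta}^M\).
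\end{thm}

We also need Vop\v enka forcing. For \(s\in I_\xi\) and \(\delta<\xi\), let \(\mathbb B(s,\delta)\) consist of the nonempty \(\OD_s\) sets \(b\subseteq(\delta^\omega)^n\), where \(n=n_b<\omega\). Put \(b\leq b'\) if every element of \(b\) extends an element of \(b'\). This poset belongs to \(N\) and has an \(\OD_s\) well-order, so we regard it as a forcing in \(\HOD_s\cap V_\xi\). If \(\mathcal D\) is dense and \(\OD_s\), then
\begin{equation}\label{eq:vop}
\text{every }u\in(\delta^\omega)^{<\omega}\text{ extends to an element of some }b\in\mathcal D.
\end{equation}
Otherwise the counterexamples of a fixed length would form a condition with no extension in \(\mathcal D\). A generic filter \(G\) determines a sequence \(z_G\) of \(\omega\)-sequences: \(z_G(n)(m)=\zeta\) if some \(b\in G\) has \(u(n)(m)=\zeta\) for all \(u\in b\). By \eqref{eq:vop}, if \(z\) is an \(N^+\)-generic enumeration of \(\delta^\omega\), then \(G_z=\{b:z\res n_b\in b\}\) is \(\HOD_s\)-generic and determines \(z\).

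Call an \(\omega\)-sequence \(w\) of ordinals, bounded below \(\xi\), \emph{small} if it lies in a generic extension of \(\HOD\) by a forcing in \(V_\xi\). Then \(M[w]\) is a generic extension of \(M\) by a forcing of size less than \(\xi\). By Vop\v enka's theorem, every \(s\in I_\xi\) is small. So is \((s,z_G)\), coded as one sequence, for generic \(G\subseteq\mathbb B(s,\delta)\). For a formula \(\varphi\), let \(\varphi^D(w,\zeta)\) say:
\[M[w]\vDash\text{``the derived model at \(\eta\) satisfies \(\varphi(i\circ w,i(\zeta))\)''}.\]
For \(w\in I_\xi\), we have \(j(w)=i\circ w\), and \(D\) is a derived model of \(M[w]\). Hence
\begin{equation}\label{eq:truth}
V_\Omega\vDash\varphi(w,\zeta)\iff\varphi^D(w,\zeta).
\end{equation}
It follows that every element of \(\cN\) is definable in \(\cN\) from an element of \(I_\xi\) and an ordinal.

The theory of \(\cN\) is an ordinal definable real, so it belongs to \(M\). By Paris's omitting types argument \cite{Paris}, carried out in \(M\), there is a countable \(N_0\equiv\cN\) all of whose ordinals are definable. Its ordinals embed into those of \(\cN\), so we take \(N_0\) to be transitive.

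\begin{defn}
A transitive structure \(P\) is \emph{realizable} if it is countable in \(M\), \(N_0\) embeds elementarily into \(P\), and \(\cH^P\) embeds elementarily into \(\cH\). A \emph{realization} of \(P\) is an elementary embedding \(\rho:(M,i\res\xi)^P\to(M,i\res\xi)\) that belongs to \(M\).
\end{defn}

By absoluteness, every realizable structure has a realization. Note that \(N_0\) is realizable.

\begin{prp}\label{prp:comparison}
There is a transitive \(\cN^*\in M\), with reals \(\R^*\), such that the following holds with \(\cH^*=\cH^{\cN^*}\). For every realizable \(P\) and realization \(\rho\), there are elementary embeddings \(k:P\to\cN^*\) and \(\rho^*:\cH^*\to j(\cH)\) such that:
\begin{enumerate}[(1)]
\item \(\rho^*\circ k=\rho\circ i^P\) on \(\cH^P\).
\item If \(X\in N^P\), then \(k\res X\in\cN^*\), and \(k[X]\in k(A)\) for all \(A\in\mu_X^P\).
\end{enumerate}
\end{prp}
\begin{proof}
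Apply Theorem \ref{thm:steel} to \(\rho\), iterating above \(\xi^P\). Let \(D^*\) be the resulting derived model. Then \(D^*\equiv V_\Omega\). By \(\AD_\R\), it has the form \(L_{\Omega^*}(\Gamma)\), where \(\Gamma=P(\R^*)\cap D^*\) is an initial segment of \(\mathrm{Hom}^M_{<\eta}\). In particular, \(D^*\in M\). Put \(\cN^*=\cN^{D^*}\) and define \(k=\pi\circ i^P\) on \(\cH^P\). This gives (1).

We have \(k\res\xi^P=\pi(i^P\res\xi^P)\in D^*\). If \(w\in M\) is small over \(P\), then \(\pi\) lifts to \(M^P[w]\), and \(D^*\) is a derived model of \(M^*[w]\). Therefore
\begin{equation}\label{eq:transfer}
D^*\vDash\varphi(k\circ w,k(\zeta))\iff\varphi^D(w,\zeta)\text{ holds over }P.
\end{equation}
By \eqref{eq:truth} and \eqref{eq:transfer}, \(k\) extends to an elementary embedding of \(P\) into \(\cN^*\). It sends the element defined from \(w\) and \(\zeta\) to the element defined in the same way from \(k\circ w\) and \(k(\zeta)\).

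By Theorem \ref{thm:facts}(5), it suffices to prove (2) for \(X=(\delta^\omega)^P\). The map \(k\res X\) is computed from \(k\res\delta\) and a real, so it belongs to \(\cN^*\). Let
\[\mu=\{A\in P:A\subseteq P_{\omega_1}(X)^P\text{ and }k[X]\in k(A)\}.\]
Suppose \(A\) is defined from \(w\) and \(\zeta\), and let \(z\in M\) be any \(P\)-generic enumeration of \(X\). Then \((w,z)\) is small over \(P\), and \(k\circ z\) enumerates \(k[X]\). By \eqref{eq:transfer}, \(A\in\mu\) if and only if a certain statement \(\psi^D(w,\dot z,\zeta)\) is forced over \(P\) by \(\Col(\omega,X)\). So \(\mu\in P\). It is a normal fine measure there, and hence equals \(\mu_X^P\).

It remains to see that \(D^*\) is independent of all choices. Suppose \(D_0=L_{\Omega_0}(\Gamma_0)\) and \(D_1=L_{\Omega_1}(\Gamma_1)\) are distinct outcomes. We may assume that either \(\Gamma_0=\Gamma_1\) and \(\Omega_0<\Omega_1\), or \(\Gamma_0\subsetneq\Gamma_1\). In the second case \(D_1\) has a sharp for \(\Gamma_0\), by \(\AD_\R\). This is the true sharp in \(M\), since \(D_1\) contains all reals of \(M\). Taking a hull of \(\Gamma_0\) in \(D_0\), we find \(\Omega'<\Omega_1\) with \(L_{\Omega'}(\Gamma_0)\equiv D_0\).

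So in both cases the theory of \(\cN\) is ordinal definable in \(D_1\). Now \(N_0\) embeds elementarily into \(\cN^{D_1}\) and believes that \(\cH\) has only countably many reals. Thus \(\cH^{N_0}\) and \(\cH^{D_1}\) have the same reals. The theory of \(N_0\) then belongs to \(\cH^{N_0}\), so it is definable in \(N_0\). This contradicts Tarski's theorem.
\end{proof}

There is only one elementary embedding \(k_0:N_0\to\cN^*\), since its action on ordinals is determined and this determines its action on \(\omega\)-sequences. It belongs to \(M\), and all the embeddings above commute with it.

The next lemma says that an elementary substructure is typical as soon as its set of ordinals is typical.

\begin{lma}\label{lma:ordinals}
In \(N\), for every \(X\) and \(A\in\mu_X\), there are an ordinal \(\gamma\), a set \(B\in\mu_\gamma\) and a parameter \(p\) with the following property. If \(\theta\) is a limit ordinal, \(\sigma\preceq V_\theta\) is countable, \(p\in\sigma\) and \(\sigma\cap\gamma\in B\), then \(\sigma\cap X\in A\).
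\end{lma}
\begin{proof}
We may assume \(X=\delta^\omega\). Choose \(s\in I_\xi\) such that \(A\) is \(\OD_s\), and let \(\mathbb B=\mathbb B(s,\delta)\). Fix an \(\OD_s\) enumeration, of length \(\gamma\), of the conditions and the \(\OD_s\) dense subsets of \(\mathbb B\). We identify these objects with their indices. Let \(p\) consist of \(X\), \(\mathbb B\) and the enumeration. A \emph{\(\tau\)-generic filter} is a filter on \(\mathbb B\cap\tau\) that meets all dense sets in \(\tau\). Let \(B\) be the set of countable \(\tau\subseteq\gamma\) such that for every \(\tau\)-generic \(G\), \(z_G\) is defined and \(\ran(z_G)\in A\).

Suppose \(\sigma\) is as in the statement. Using \eqref{eq:vop} and elementarity, build an enumeration \(z\) of \(\sigma\cap X\) such that \(G_z\cap\sigma\) meets every dense set in \(\sigma\cap\gamma\). This filter determines \(z\), so \(\sigma\cap X\in A\).

To see that \(B\in\mu_\gamma\), we may suppose that all of these objects are in \(N_0\), and show \(k_0[\gamma]\in k_0(B)\). A \(k_0[\gamma]\)-generic filter in \(\cN^*\) has the form \(k_0[G]\), where \(G\in M\) is generic over \(\HOD_s^{N_0}\). The sequence it determines is obtained by applying \(k_0\) to the entries of \(z_G\). By \eqref{eq:transfer}, the range of that sequence lies in \(k_0(A)\) if and only if a fixed statement \(\psi^D(s,z_G,\zeta)\) holds. Some \(b\in G\) decides this statement. Take an \(N_0\)-generic enumeration \(z\in M\) of \(X\) that begins with an element of \(b\). Then \(b\in G_z\), and the range associated with \(G_z\) is \(k_0[X]\), which lies in \(k_0(A)\). So \(b\) decides the statement positively.
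\end{proof}

\section{Supercompactness}
We first prove completeness for well-ordered families.

\begin{lma}\label{lma:complete}
In \(N\), if \(\alpha\) is a double successor and \(\gamma\) is an ordinal, then \(U_{\alpha,\gamma}\) is \(\kappa_\alpha\)-complete and normal.
\end{lma}
\begin{proof}
Let \(Y=V_\alpha\). Normality follows from completeness. Indeed, let \(A_\zeta\in U_{\alpha,\gamma}\) for \(\zeta<\gamma\). For each \(f:Y\to\gamma\), the set \(\bigcap_{\zeta\in\ran(f)}A_\zeta\) is large, and we can take the diagonal intersection over \(f\) using the normality of \(\mu_{V_\theta}\).

Suppose completeness fails. Let \(\nu<\kappa_\alpha\) be least such that some \(g:P(\gamma)\to\nu\) is not almost everywhere constant. By minimality, for each \(\zeta<\nu\) we have \(g>\zeta\) almost everywhere. Let \(X=V_\theta\), where \(\theta>\gamma\) is suitable for \(\alpha\). By normality, \(\mu_X\) contains
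\[A=\{\tau\in P_{\omega_1}(X):g(\tau[Y]\cap\gamma)>\zeta\text{ for all }\zeta\in\tau\cap\nu\}.\]
Choose a double successor \(\alpha'>\theta\), and let \(Y'=V_{\alpha'}\) and \(\delta=\kappa_{\alpha'}\).

We may assume that all of these objects belong to \(N_0\). We identify \(N_0\) with its image under \(k_0\), so that \(N_0\preceq\cN^*\), and we identify countable elementary substructures of \(\cN^*\) with their transitive collapses. In \(\cN^*\), put
\[\sigma=X\cap N_0,\qquad b=g(\sigma[Y]\cap\gamma).\]

For \(Z\in\{Y,Y'\}\), let \(\Hull(Z)\) be the set of elements of \(\cN^*\) definable from parameters in \(N_0\cup Z\). This is an elementary substructure. To see this, consider an existential statement with a variable parameter \(y\in Z\). When true, it has a witness definable from some \(w\in I_\xi\) and an ordinal, and we can take the least such ordinal. By the inaccessibility of \(\xi\) and Lemma \ref{lma:collection}, a single function on \(Z\) lists enough sequences \(w\) to serve for all \(y\). Such a function exists in \(N_0\).

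A function from \(Y'\) to the ordinals has range of order type less than \(\delta\). So every ordinal in \(\Hull(Y')\) is definable from parameters in \(N_0\) and one ordinal below \(\delta\).

In \(M\), take a countable \(Q\preceq\Hull(Y')\) with \(N_0\cup\{\sigma\}\subseteq Q\). Then \(b\in Q\). Since \(\cH^*\) embeds into \(j(\cH)\), \(Q\) is realizable. Choose a realization \(\rho\) with \(\rho(b)\) as small as possible, and let \(k_Q\) and \(\rho_Q^*\) be given by Proposition \ref{prp:comparison}. The map \(k_Q\) fixes \(N_0\) pointwise. It fixes \(\sigma\), because \(\sigma\) is countable in \(Q\), and so it fixes \(b\). It is determined by its restriction to \(Y'\), so it belongs to \(M\). Replacing \(Q\) with \(k_Q[Q]\), we may assume that \(k_Q\) is the inclusion.

\begin{clm}\label{clm:min}
If \(e:\cH^Q\to\cH^*\) is elementary, then \(e(b)\geq b\).
\end{clm}
\begin{proof}
We have \(\rho^*_Q(b)=\rho(i^Q(b))=j(\rho(b))\). If \(e(b)<b\), then \(\rho_Q^*\circ e\) embeds \(\cH^Q\) into \(j(\cH)\) and sends \(b\) below \(j(\rho(b))\). So some embedding of \(\cH^Q\) into \(\cH\) sends \(b\) below \(\rho(b)\). Restrict it to \(M^Q\). By absoluteness, \(M\) contains a realization with the same value at \(b\). This contradicts the choice of \(\rho\).
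\end{proof}

Let \(P=Q\cap\Hull(Y)\). Then \(N_0\preceq P\preceq Q\), and every element of \(P\) is definable from parameters in \(N_0\cup(Y\cap Q)\). Since \(|\nu|\leq^*|Y|\), we have \(b\in P\). Apply Proposition \ref{prp:comparison} to \(P\) and the restriction of \(\rho\), obtaining \(k\) and \(\rho_P^*\). By item (1) of that proposition,
\begin{equation}\label{eq:agree}
\rho_P^*\circ k=\rho_Q^*\quad\text{on }\cH^P.
\end{equation}

\begin{clm}\label{clm:extend}
There is an elementary \(e:\cH^Q\to\cH^*\) with \(e(b)=k(b)\).
\end{clm}
\begin{proof}
Let \(a\in\cN^*\) enumerate \(Q\cap\delta\). Take \(\theta'\in N_0\) above \(\delta\) and suitable for \(\alpha\). By Proposition \ref{prp:comparison}(2), the set \(\sigma'=V_{\theta'}\cap N_0\) satisfies the conclusion of Proposition \ref{prp:types} for \(\delta\) in \(\cN^*\). Let \(t\) be the tower it provides for \(a\). Each \(t_n\) lies in \(\sigma'[Y]\) and is definable from \(a\res n\) and an element of \(N_0\). So \(t_n\in P\). Moreover, for \(B\in P\) with \(B\subseteq\delta^n\),
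\begin{equation}\label{eq:type}
B\in t_n\iff a\res n\in B.
\end{equation}

By Proposition \ref{prp:comparison}(2), the tower \(t'=(k(t_n))_{n<\omega}\) belongs to \(\cN^*\). We claim it is countably complete there. Otherwise \(t'\in p[S_\delta]\), while \(t\in p[T_\delta]\). Both trees belong to \(\cH^{N_0}\). By \eqref{eq:agree}, \(\rho^*_P\circ t'=\rho^*_Q\circ t\) and \(\rho_P^*(S_\delta)=\rho_Q^*(S_\delta)\). Thus the projections of \(\rho_Q^*(T_\delta)\) and \(\rho_Q^*(S_\delta)\) intersect. But by elementarity, \(j(\cH)\) has a rank function on the tree of attempts to find a common element.

So there is \(a'\in\cN^*\) with \(a'\res n\in k(B)\) for all \(n\) and all \(B\in t_n\cap P\). By \eqref{eq:type}, for all \(B\in P\) with \(B\subseteq\delta^n\),
\[a\res n\in B\iff a'\res n\in k(B).\]
Taking \(B\in N_0\), we see that \(a\res n\) and \(a'\res n\) satisfy the same formulas with parameters in \(N_0\). Every element of \(\cH^Q\) is definable from such parameters and some \(a\res n\). Hence \(a(m)\mapsto a'(m)\) extends to an elementary \(e:\cH^Q\to\cH^*\). Finally, \(b=a(m)\) for some \(m\). Taking \(B=\{u\in\delta^{m+1}:u(m)=b\}\) gives \(a'(m)=k(b)\).
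\end{proof}

The two claims give \(k(b)\geq b\). On the other hand, let \(\tau=k[X\cap P]\). By Proposition \ref{prp:comparison}(2), \(\tau\in A\). Every element of \(X\cap P\) has the form \(f(y)\) with \(f\in\sigma\) and \(y\in Y\cap P\), and \(k\) sends it to \(f(k(y))\). So \(\sigma\subseteq\tau\subseteq\sigma[Y]\), and \(\tau[Y]=\sigma[Y]\) by Lemma \ref{lma:hulls}. Since \(k(b)\in\tau\cap\nu\),
\[b=g(\tau[Y]\cap\gamma)>k(b).\]
This is a contradiction.
\end{proof}

\begin{lma}\label{lma:reflection}
In \(N\), let \(\alpha\) be a double successor and \(A\in\mu_X\). Then \(A\cap P_{\omega_1}(x)\in\mu_x\) for \(U_{\alpha,X}\)-almost every \(x\).
\end{lma}
\begin{proof}
First let \(X\) be an ordinal \(\gamma\). The sets \(A\) satisfying the conclusion form a fine measure on \(P_{\omega_1}(\gamma)\). Suppose \(h(\tau)\in\tau\) for all nonempty \(\tau\). Then \(h\) has a \(\mu_x\)-almost constant value \(h'(x)\in x\), and \(h'\) is almost everywhere constant by Lemma \ref{lma:complete}. So the measure is normal, and by uniqueness it is \(\mu_\gamma\).

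In general, take \(\gamma\), \(B\) and \(p\) from Lemma \ref{lma:ordinals}, and a sufficiently large suitable \(\theta\). For \(U_{\alpha,V_\theta}\)-almost every \(x\), we have \(p\in x\preceq V_\theta\) and \(B\cap P_{\omega_1}(x\cap\gamma)\in\mu_{x\cap\gamma}\). For such \(x\), \(\mu_x\)-almost every \(\tau\) satisfies \(p\in\tau\preceq V_\theta\) and \(\tau\cap\gamma\in B\). Hence \(\tau\cap X\in A\). Now project to \(x\cap X\).
\end{proof}

\begin{thm}\label{thm:main}
In \(N\), \(\kappa_\alpha\) is supercompact for every infinite ordinal \(\alpha\).
\end{thm}
\begin{proof}
For \(\alpha=\omega\), this is Theorem \ref{thm:facts}(1). Let \(\alpha>\omega\), let \(Y=V_\alpha\), and let \(\theta\) be suitable for \(\alpha+1\). It suffices to show that \(U=U_{\alpha,V_\theta}\) is \(Y\)-complete. Normality then follows as at the start of the proof of Lemma \ref{lma:complete}, and we can project to any \(X\subseteq V_\theta\).

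Suppose first that \(\alpha\) is a double successor. Let \(A_y\in U\) for \(y\in Y\). By normality, \(\mu_{V_\theta}\) contains
\[A=\{\tau:\tau[Y]\in A_y\text{ for all }y\in\tau\cap Y\}.\]
By Lemma \ref{lma:reflection}, for almost every \(\sigma\preceq V_\theta\), the set \(A\) is cofinal in \(P_{\omega_1}(\sigma[Y])\). For such \(\sigma\) and any \(y\in Y\), choose \(\tau\in A\) with \(\sigma\cup\{y\}\subseteq\tau\subseteq\sigma[Y]\). Then \(\sigma[Y]=\tau[Y]\in A_y\). Thus \(\bigcap_yA_y\in U\).

Next, let \(\alpha\) be any successor, and put \(Y'=V_{\alpha+1}\). Let \(U^x\) be the image of \(\mu_x\) under \(\tau\mapsto\tau[Y]\). By Lemma \ref{lma:reflection} at \(\alpha+1\),
\[U=U_{\alpha+1,V_\theta}\ulim_xU^x.\]
The outer measure is \(Y\)-complete by the first case. So it suffices to show that almost every \(U^x\) is \(Y\)-complete.

Fix a filtration \((\Gamma_\delta)_{\delta<\kappa_\alpha}\) of \(Y'\). Let \(x=\sigma[Y']\), where \(\sigma\preceq V_\theta\) contains \(\alpha\) and the filtration. Suppose \(\tau\preceq V_\theta\) is countable and \(\sigma\subseteq\tau\subseteq x\). We claim that
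\[\tau[Y]=\sigma\Bigl[\bigcup\nolimits_{\delta<\sup(\tau\cap\kappa_\alpha)}\Gamma_\delta\Bigr].\]
If \(\delta\in\tau\), then \(\Gamma_\delta\subseteq\tau[Y]\), which gives one inclusion. For the other, each element of \(\tau[Y]\) has the form \(f(z)(y)\) with \(f\in\sigma\), \(z\in\tau\cap Y'\) and \(y\in Y\). Using a pairing function on \(Y'\) that belongs to \(\sigma\), the codes of the pairs \((z,y)\) for \(y\in Y\) all lie in one \(\Gamma_\delta\). By elementarity we can take \(\delta\in\tau\).

So \(U^x\) is an image of the measure obtained from \(\mu_x\) by \(\tau\mapsto\sup(\tau\cap\kappa_\alpha)\). That measure is uniform and weakly normal, and it concentrates on ordinals of countable cofinality. It is therefore \(W_\alpha\), which is \(Y\)-complete.

Finally, let \(\alpha\) be a limit. For each successor \(\beta\in(\omega,\alpha)\), we have \(\sigma[Y]=(\sigma[V_\beta])[Y]\) almost everywhere. So \(U\) is an image of \(U_{\beta,V_\theta}\) and is \(V_\beta\)-complete. Since \(\lambda_\alpha\) is singular, \(|\cf(\alpha)|\leq^*|V_\beta|\) for some such \(\beta\). It follows that \(U\) is \(Y\)-complete.
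\end{proof}

\section{Consequences for choiceless cardinal structure}

\subsection{Consecutive supercompact cardinals}

\begin{cor}\label{cor:alephs}
Relative to a Woodin limit of Woodin cardinals, it is consistent with \(\ZF+\DC\) that \(\aleph_{\omega+1}\) and every \(\aleph_n\) with \(0<n<\omega\) are supercompact to ordinals.
\end{cor}
\begin{proof}
Let \(g\subseteq\Col(\omega,\R)\) be \(N\)-generic. Given \(\alpha>\omega\) and \(\gamma\), consider a name \(\dot h\) for an ordinal-valued function on \(P_{\kappa_\alpha}(\gamma)^N\) that is either regressive or bounded by a fixed ordinal below \(\kappa_\alpha\). For each condition \(p\), there is a \(U_{\alpha,\gamma}\)-large set on which \(p\) either always forces the same value for \(\dot h(x)\) or never decides it. By \(\R\)-completeness, one large set works for all \(p\), and \(\dot h\) is forced to be constant on this set. So \(U_{\alpha,\gamma}\) generates a normal fine \(\kappa_\alpha\)-complete ultrafilter in \(N[g]\).

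In particular, each such \(\kappa_\alpha\) remains a cardinal, while all ordinals below \(\kappa_{\omega+1}\) become countable. By Theorem \ref{thm:facts}(4), \(\kappa_{\omega+n}=\aleph_n\) for \(0<n<\omega\) and \(\kappa_{\omega+\omega}=\aleph_{\omega+1}\) in \(N[g]\).

By Lemma \ref{lma:hulls}, every name belongs to some \(x\preceq V_\theta\), for \(\theta\) arbitrarily large, with \(\Col(\omega,\R)\subseteq x\) and \(|x|\leq^*|\R|\). The generic extension of \(x\) is a countable elementary substructure of \(V_\theta[g]\). This gives \(\DC\).
\end{proof}

\subsection{Patterns of measurable cardinals}

\begin{thm}\label{thm:patterns}
Let \(A\subseteq\xi\) belong to \(N^+\). In a forcing extension of \(N^+\) there is a transitive model of \(\ZF\) of height \(\xi\) in which \(\aleph_{\zeta+1}\) carries a normal measure for \(\zeta\in A\), \(\aleph_{\zeta+1}\) has cofinality \(\omega\) for \(\zeta\notin A\), and all uncountable limit cardinals are singular.
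\end{thm}

We force over \(N^+\), and \(V_\alpha\), \(\kappa_\alpha\) and \(\lambda_\alpha\) are computed there. The forcing is a finite support product of tree Prikry forcings in the style of Gitik \cite{Gitik80}. We cannot choose cofinal sequences for all ordinals of countable cofinality, so we use all such sequences at once.

Let \(R\) be the set of \(\beta\in(\omega,\xi)\) that are not limits of countable cofinality. Let \(E\) be the set of \(\beta\in R\) such that the order type of \(R\cap\beta\) is not in \(A\). There are three kinds of \emph{coordinates} \(c\). Each has a level \(\ell(c)\), a set \(S^c\), and filters \(U^c_n\) on \(S^c\) for \(n<\omega\).
\begin{enumerate}[(a)]
\item There is one coordinate of level \(\omega\), with \(S^c=\R\) and \(U^c_n=\{\R\}\).
\item For each \(\beta\in E\), there is one of level \(\beta\), with \(S^c=\kappa_\beta\) and \(U^c_n=W_\beta\).
\item Let \(\alpha\in(\omega,\xi)\) be a limit of countable cofinality. For each \(\gamma\in[\lambda_\alpha,\kappa_{\alpha+1})\) and each increasing sequence \((\beta_n)_{n<\omega}\) cofinal in \(\alpha\) with \(\beta_0>\omega\), there is one of level \(\alpha\), with \(S^c=P_{\lambda_\alpha}(\gamma)\) and \(U^c_n=U_{\beta_n,\gamma}\).
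\end{enumerate}
We use two properties of the coordinates.
\begin{enumerate}[(i)]
\item If \(\ell(c)<\delta\), then \(|S^c|\leq^*|V_\delta|\).
\item If \(\delta\in R\) and \(\delta\leq\ell(c)\), then \(U^c_n\) is a \(V_\delta\)-complete ultrafilter for all large \(n\).
\end{enumerate}
Property (ii) follows from Theorem \ref{thm:main}. For (i) in case (c), fix a surjection from \(V_{\alpha+1}\) onto \(\gamma\). By Lemma \ref{lma:collection}, every nonempty \(x\in S^c\) is the image under it of the range of a function from \(V_\alpha\) to \(V_{\alpha+1}\). Such functions are coded by elements of \(V_{\alpha+1}\).

Order the coordinates lexicographically. For a finite set \(F\) of coordinates, let \(S^F=\prod_{c\in F}S^c\), and let \(U^F_n\) be the iterated product of the \(U^c_n\) in this order. A condition is a triple \((F,s,T)\) with the following properties: \(T\) is a tree on \(S^F\), the \emph{stem} \(s\in T\) is comparable with every node, and each node \(t\supseteq s\) has a \(U^F_{|t|}\)-large set of immediate successors. Put \((F',s',T')\leq(F,s,T)\) if \(F\subseteq F'\), \(|s|\leq|s'|\), and \(T'\) projects into \(T\).

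Conditions with the same \(F\) and \(s\) are compatible. Since \(U^{F'}_n\) projects to \(U^F_n\), restriction to \(F\) is a projection of forcings. Let \(G\) be generic, and let \(g_F\in(S^F)^\omega\) be the generic sequence at \(F\). Let \(\cG_F\) be the set of sequences in \((S^F)^\omega\) that eventually agree with \(g_F\), and put \(\cG=(\cG_F)_F\).

Let \(\cS\) consist of the sets that are hereditarily definable in \((N^+[G],N^+)\) from \(\cG\), elements of \(N^+\), and finitely many \(g_F\). This is a model of \(\ZF\) containing \(\cG\). The model for Theorem \ref{thm:patterns} will be \(V_\xi^{\cS}\).

For a formula \(\varphi\) and \(a\in N^+\), let \(Z^F_\varphi(a)\) be the set of stems \(s\) such that some \((F,s,T)\) forces \(\varphi(a,\dot g_F,\dot\cG)\).

\begin{lma}\label{lma:homogeneity}
If \(h\in\cG_F\), then for all large \(m\), \(\varphi(a,h,\cG)\) holds if and only if \(h\res m\in Z^F_\varphi(a)\).
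\end{lma}
\begin{proof}
Permuting the possible values at finitely many pairs \((c,n)\) gives an automorphism of the dense set of conditions whose stems mention these pairs. Such automorphisms fix \(\cG\). In particular, \(h\) comes from a generic filter with the same extension and the same \(\cG\), so we may assume \(h=g_F\).

If \(p\) forces \(\varphi(a,\dot g_F,\dot\cG)\), then so does its restriction to \(F\). Otherwise, some \(q\) below that restriction forces the negation. Extend \(p\) and \(q\) so that they have the same coordinates and their stems have the same length and agree on \(F\). Transpositions outside \(F\) carry one stem to the other, making the conditions compatible, which is impossible.

The same applies to \(\neg\varphi\). So some \((F,s,T)\in G\) decides the statement, and every node of \(T\) above \(s\) is the stem of a condition deciding it in the same way. Finally, \(Z^F_\varphi(a)\) and \(Z^F_{\neg\varphi}(a)\) are disjoint.
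\end{proof}

\begin{lma}\label{lma:rowbottom}
Suppose \(\delta\in R\), all coordinates in \(F\) have level at least \(\delta\), and \(|J|\leq^*|V_\delta|\) in \(N^+\). If \(\tau:(S^F)^{<\omega}\to P(J)\) belongs to \(N^+\), then so does \((\tau(g_F\res m))_{m<\omega}\).
\end{lma}
\begin{proof}
Take a condition \((F,s,T)\) with \(s\) so long that \(U^F_n\) is a \(V_\delta\)-complete ultrafilter for \(n\geq|s|\). For each \(m\geq|s|\), the function \(\tau\) has a constant value \(\tau_m\) on almost all extensions of \(s\) of length \(m\), in the sense of the product measure. Call \(t\supseteq s\) good if for every \(m\geq|t|\), almost all extensions of \(t\) of length \(m\) have value \(\tau_m\). By countable completeness, almost all immediate successors of a good node are good. So we can shrink \(T\) to good nodes. The resulting condition forces \(\tau(\dot g_F\res m)=\tau_m\) for all \(m\geq|s|\).
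\end{proof}

\begin{lma}\label{lma:preserve}
If \(\beta\in R\setminus E\), then \(W_\beta\) generates a normal measure in \(\cS\). If \(\beta\in E\), then \(\kappa_\beta\) is a cardinal of cofinality \(\omega\) in \(\cS\).
\end{lma}
\begin{proof}
Let \(\kappa=\kappa_\beta\), and suppose first that \(\beta\notin E\). Then no coordinate has level \(\beta\). Let \((B_v)_{v<\kappa}\in\cS\) be a sequence of subsets of \(\kappa\), defined from \(g_F\). Split \(F\) into \(F_0\) and \(F_1\), consisting of the coordinates of level below and above \(\beta\) respectively. Let \(Z(\zeta,v)\) be the set of stems associated with the statement \(\zeta\in B_v\). For a stem \(r\) on \(F_1\), put
\[\tau(r)=\{(\zeta,v,s):(s,r)\in Z(\zeta,v)\}\subseteq\kappa\times\kappa\times(S^{F_0})^{<\omega}.\]
By Lemma \ref{lma:rowbottom} with \(\delta=\beta+1\), the family of sets
\[Z'(\zeta,v)=\{s:(\zeta,v,s)\in\tau(g_{F_1}\res|s|)\}\]
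belongs to \(N^+\). By Lemma \ref{lma:homogeneity}, \(\zeta\in B_v\) if and only if \(g_{F_0}\res m\in Z'(\zeta,v)\) for all large \(m\).

We have \(|(S^{F_0})^{<\omega}|\leq^*|V_\beta|\). So for each \(v\), the function \(\zeta\mapsto Z'(\zeta,v)\) has a \(W_\beta\)-large fiber \(C_v\). The sequence \((C_v)_{v<\kappa}\) is in \(N^+\), and each \(C_v\) is contained in \(B_v\) or disjoint from it. Thus \(W_\beta\) generates a normal \(\kappa\)-complete ultrafilter.

Now suppose \(\beta\in E\). The coordinate of level \(\beta\) adds a cofinal \(\omega\)-sequence. If \(\kappa\) were collapsed, \(\cS\) would contain a well-order of type \(\kappa\) on some \(\nu<\kappa\). Repeat the first paragraph with \(\nu\times\nu\) in place of \(\kappa\times\kappa\) and with \(\delta=\beta\), putting the coordinate of level \(\beta\) into \(F_1\). This shows that the well-order belongs to \(N^+[g_{F_0}]\). But the second paragraph shows that \(\kappa\) is measurable in that model.
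\end{proof}

\begin{lma}\label{lma:inaccessible}
The cardinal \(\xi\) is strongly inaccessible in \(\cS\).
\end{lma}
\begin{proof}
For \(\delta<\xi\), let \(X_\delta\) be the set of triples \((b,F',h)\), where \(b\in V_\delta\), \(F'\) is a finite set of coordinates of level less than \(\delta\), and \(h\in\cG_{F'}\). Let \(J\) be the set of triples \((b,F',d)\), where \(d\) is a finite list of changes to be made to a sequence in \((S^{F'})^\omega\). Let \(\delta'>\delta\) be least in \(R\) such that \(|J|\leq^*|V_{\delta'}|\).

Suppose \(B\subseteq X_\delta\) is in \(\cS\) and is defined from \(g_F\). Let \(F_0\) consist of the coordinates in \(F\) of level less than \(\delta'\), and let \(F_1=F\setminus F_0\). Given \((b,F',h)\in X_\delta\), let \(h'\in\cG_{F'\cup F_0}\) agree with \(g_{F_0}\) on \(F_0\) and with \(h\) elsewhere. Let \(d\) list the changes that recover \(h\) from \(h'\). Membership of \((b,F',h)\) in \(B\) is then a statement about \((b,F',d)\) and the sequence \((h',g_{F_1})\).

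Apply Lemmas \ref{lma:homogeneity} and \ref{lma:rowbottom} as in the previous proof, now at \(\delta'\). We obtain \((\tau_m)_{m<\omega}\in N^+\) such that
\[(b,F',h)\in B\iff(b,F',d,h'\res m)\in\tau_m\text{ for all large }m.\]
The rank of \((\tau_m)_{m<\omega}\) has a bound \(\delta''\in[\delta',\xi)\) that is computed from \(\delta\) in \(N^+\). Since \(B\) is decoded from this sequence and \(g_{F_0}\), \(\cS\) contains a surjection from \(X_{\delta''}\) onto \(P(X_\delta)^{\cS}\), uniformly in \(\delta\). By recursion, using the regularity of \(\xi\) in \(N^+\) at limit stages, every \(V_\beta^{\cS}\) with \(\beta<\xi\) is a surjective image of some \(X_\delta\) in \(\cS\).

Finally, let \(f:X_\delta\to\xi\) be in \(\cS\), defined from \(g_F\). By Lemma \ref{lma:homogeneity}, each value \(f(b,F',h)\) is determined by \((b,F',d)\) and a stem on \(F'\cup F\). So \(\ran(f)\) is contained in the range of a function in \(N^+\) whose domain belongs to \(N\). It is therefore bounded in \(\xi\).
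\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:patterns}]
By Lemma \ref{lma:inaccessible}, \(V_\xi^{\cS}\vDash\ZF\). The coordinate of kind (a) makes every ordinal below \(\kappa_{\omega+1}\) countable. At a coordinate of kind (c), fineness implies that \(\gamma\) is the union of the generic sequence. The terms of this sequence have order type less than \(\lambda_\alpha\), so \(|\gamma|=|\lambda_\alpha|\) in \(\cS\). Thus no cardinals remain in \((\lambda_\alpha,\kappa_{\alpha+1})\) when \(\alpha\) is a limit of countable cofinality in \(N\).

By Theorem \ref{thm:facts}(4) and Lemma \ref{lma:preserve}, the uncountable cardinals of \(V_\xi^{\cS}\) are exactly the \(\kappa_\beta\) for \(\beta\in R\) and the \(\lambda_\alpha\) for limit \(\alpha>\omega\). The \(\lambda_\alpha\) are the limit cardinals, and they are already singular in \(N\). If \(\beta\in R\) and \(R\cap\beta\) has order type \(\zeta\), then \(\kappa_\beta=\aleph_{\zeta+1}\). The theorem now follows from Lemma \ref{lma:preserve} and the definition of \(E\).
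\end{proof}

This construction is not shown to preserve either \(\DC\) or supercompactness, so the following question remains.

\begin{qst}
Is it consistent with \(\ZF+\DC\) that every successor cardinal is supercompact to ordinals?
\end{qst}

\end{document}
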